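\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Qb}{\breve{\Q}_p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fil}{Fil}

\title{Properness of the eigencurve modulo powers of $p$}
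\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a form of the properness of the Coleman--Mazur eigencurve in which the analytic family is replaced by a congruence. Take any set of finite slope overconvergent eigenforms that are congruent modulo $p^m$ and have slopes at most $p^{m/2-c}$, where $c$ depends only on $p$. If the slopes are not all equal, then the weights are close to an integer $k$, and the slopes either take two values with sum $k-1$ or lie, together with $(k-1)/2$, in an interval $[H,pH]$. The properness theorem of Diao and Liu follows at once. The exponent $m/2$ and the ratio $p$ are optimal for every prime, already for classical forms. We also prove a version for Galois representations of any dimension over any $p$-adic field.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

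Fix a prime $p$, and normalize the valuation $v$ of $\C_p$ by $v(p)=1$. By an \emph{eigenform} we mean a normalized overconvergent $p$-adic Hecke eigenform $f$ with $a_p(f)\neq0$. It is a point of the eigencurve $\cE$ of some tame level \cite{CM,Buz}. It has a slope $v(a_p(f))$ and a weight $w_f:\Z_p^\times\to\C_p^\times$.

Coleman and Mazur asked whether the slope can tend to infinity along a family of eigenforms over a punctured disc. The assertion that it cannot is called the properness of $\cE$. After partial results of Buzzard--Calegari \cite{BC} and Calegari \cite{Cal}, it was proved by Diao and Liu \cite{DL}, and Ye \cite{Ye} found a second proof that avoids Galois representations. For Hilbert eigenvarieties there are results of Hattori \cite{Hat} and, very recently, of Zhu \cite{Zhu}.

All of these theorems concern analytic families, and the naive analogue for sequences is false: Coleman and Stein \cite{CS} constructed sequences of eigenforms whose limits have infinite slope. We show that analyticity is nevertheless inessential. Say that two eigenforms are \emph{congruent modulo $p^m$} if their eigenvalues $a_\ell$ are congruent modulo $p^m$ for all but finitely many primes $\ell$. Even a congruence between the eigenvalues $a_p$ would, on its face, say nothing about slopes larger than $m$. Our main theorem controls slopes that are exponentially large in $m$.

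\begin{thm}
\label{thm:main}
There is a constant $c$, depending only on $p$, with the following property. Let $m\ge2c$ be an integer. Let $S$ be a set of eigenforms, of any weights and tame levels, that are pairwise congruent modulo $p^m$ and have slopes at most $p^{m/2-c}$. Suppose that these slopes are not all equal. Then there is an integer $k\ge2$ such that
\[
w_f(a)\equiv a^k \pmod{p^{m/2-c}}\qquad(f\in S,\ a\in\Z_p^\times),
\]
and at least one of the following holds.
\begin{enumerate}
\item[(i)] Exactly two slopes occur in $S$, and their sum is $k-1$.
\item[(ii)] The slopes in $S$ and the number $(k-1)/2$ all lie in one interval $[H,pH]$.
\end{enumerate}
In particular, three distinct slopes $h_1<h_2<h_3$ in $S$ satisfy $h_3\le ph_1$.
\end{thm}

Case (i) occurs for the two $p$-stabilizations of a form of level prime to $p$. If the slope tended to infinity along a punctured disc, the last sentence would fail already for slopes of size $O(m)$. So the theorem of Diao and Liu is a consequence (Corollary~\ref{cor:proper}), with exponential room to spare. Another consequence is that, for a classical form of weight $k$ and level prime to $p$, a congruence of depth $2\log_pk+O(1)$ determines $v(a_p)$ whenever $v(a_p)<(k-1)/(p+1)$ (Corollary~\ref{cor:classical}). This is the range in which Gouv\^ea \cite{Gou} observed almost all slopes to lie.

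Neither the exponent $m/2$ nor the ratio $p$ can be improved.

\begin{thm}
\label{thm:sharp}
For every prime $p$ there is a constant $C$ such that each of the following occurs, for a sequence of integers $m\to\infty$, for three classical eigenforms of bounded tame level that are congruent modulo $p^m$.
\begin{enumerate}
\item The slopes satisfy $0=h_1<h_2<h_3\le p^{m/2+C}$.
\item The slopes satisfy $0<h_1<h_2<h_3\le p^{m/3+C}$, and $h_3/h_1\to p$.
\end{enumerate}
\end{thm}

In the second example the slopes approach, in ratio, the endpoints of Gouv\^ea's interval $[\frac{k-1}{p+1},\frac{p(k-1)}{p+1}]$. We do not determine whether this interval can always be used in case (ii).

\subsection{Method of proof}

Like Diao and Liu, we start from Kisin's theorem \cite{Kis} that the Galois representation of an eigenform has a crystalline period $z$ with Frobenius eigenvalue $a_p$. We measure $z$ with the Gauss valuations $v_r$ of Fargues and Fontaine \cite{FF}. The function $r\mapsto v_r(z)$ is concave, and its increase from $r$ to $pr$ is the slope. Its derivative, suitably normalized, is a winding number that we call the degree.

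The point is that degrees can be compared in two ways. As real numbers they are bounded in terms of the slope. On the other hand, an element of the period ring that is Galois invariant modulo $p^m$ has degree divisible by $p^{m-O(1)}$. Among $n+1$ periods of congruent $n$-dimensional representations there is a linear relation, and one of its coefficients is invariant modulo $p^{m/n}$. So at every $r$ two of the degrees are equal, and concavity does the rest. This gives the following local theorem.

Let $K/\Q_p$ be finite, with ramification index $e$ and residue field of order $q$, and let $\varphi_q$ be the $q$-power Frobenius. Say that a representation $V$ of $G_K$ over a finite extension $L$ of $\Q_p$ \emph{has a period of slope $h$} if $D^+_{\mathrm{cris}}(V)^{\varphi_q=\alpha}\ne0$ for some $\alpha\in L^\times$ with $v(\alpha)=h$.

\begin{thm}
\label{thm:local}
Let $m\ge nc$. Let $V_0,\dots,V_n$ be $n$-dimensional representations of $G_K$ over $L$, with stable lattices that are isomorphic modulo $p^m$. Suppose that each $V_i$ has a period of slope $h_i\le p^{m/n-c}/e$. If $h_{i+1}>qh_i$ for $1\le i<n$, then $h_0$ is one of $h_1,\dots,h_n$.
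\end{thm}

The exponent $m/n$ is again optimal (Remark~\ref{rem:exponent}). For Theorem~\ref{thm:main} we use oddness to replace congruent lattices by congruent traces, and we obtain the integer $k$ from the determinant of two periods.

The divisibility of degrees is proved by Tate's method of decompletion \cite{Tate}, in the form used by Cherbonnier and Colmez \cite{CC}. The degree plays the role of the exponent of a $p$-adic differential equation on an annulus, as in the work of Christol and Mebkhout \cite{ChM}.

For Theorem~\ref{thm:sharp} we use classical hypergeometric Pad\'e approximants to construct crystalline representations of large slope close to the representation of a Tate curve. We then show that some of them are modular. Other constructions of congruent crystalline representations, and of semistable limits of them, are due to Berger--Li--Zhu \cite{BLZ} and Chitrao--Ghate--Yasuda \cite{CGY}.

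\subsection{Organization}

Section~\ref{sec:degrees} defines degrees, proves their divisibility, and relates them to slopes. Section~\ref{sec:proper} proves Theorems~\ref{thm:local} and~\ref{thm:main} and the two corollaries. Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}.

\section{Degrees of crystalline periods}
\label{sec:degrees}

Write $G=G_{\Q_p}$, let $I\subset G$ be the inertia group, and let $\chi$ be the cyclotomic character. For real $A$, a congruence modulo $p^A$ means that the difference has valuation at least $A$. The valuation of a vector or matrix is the least valuation of its entries. In this section $O(1)$ is bounded in terms of $p$ alone.

\subsection{Gauss valuations}

Let $\C_p^\flat$ be the tilt of $\C_p$, with ring of integers $\cO^\flat$ and the usual elements $p^\flat$ and $\eps$. For $r>0$, put
\[
v_r\Big(\sum_n p^n[x_n]\Big)=\min_n\,(n+rv(x_n))
\]
on $W(\cO^\flat)[1/p,1/[p^\flat]]$. Let $B_r$ be the completion for $v_r$. Let $B_J$ and $B$ be the completions for all $v_r$ with $r$ in a compact interval $J$ and in $(0,\infty)$, respectively.

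We recall some facts from \cite[Chapter 1]{FF}. The valuation $v_r$ is multiplicative and $G$-invariant, and $v_r(\varphi b)=v_{pr}(b)$. For nonzero $b\in B$, the function $r\mapsto v_r(b)$ is, on each compact interval, the minimum of finitely many affine functions with rational coefficients. The ring $B$ contains $\Qb=W(\overline{\F}_p)[1/p]$ and $\bigcap_n\varphi^n(B^+_{\mathrm{cris}})$, and in particular $t=\log[\eps]$. Put $\tau(r)=v_r(t)$, so that $\tau(pr)=\tau(r)+1$.

Let $X_n=[\eps^{1/p^n}]$ and $T_n=X_n-1$ for $n\ge0$, and suppose that $1/p<r<1$. The ratio $T_n/T_{n+1}$ is a unit of $W(\cO^\flat)$ times $\varphi^{-n}([p^\flat]-p)$, so it has valuation $r/p^n$. Since $v_r(T_n)\to0$ and $t=\log(1+T_0)$, we get
\begin{equation}
\label{eq:tau}
\tau(r)=\frac{pr}{p-1}>\frac1{p-1},\qquad v_r(T_n)=\frac{\tau(r)}{p^n}\qquad(1/p<r<1).
\end{equation}

Let $E$ be a finite extension of $\Qb$, with uniformizer $\pi$. Extend $v_r$ to $B_r\otimes_{\Qb}E$ by
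\[
v_r\Big(\sum_{0\le i<[E:\Qb]}b_i\pi^i\Big)=\min_i\,(v_r(b_i)+iv(\pi)).
\]
The group $I$ acts on this ring $E$-linearly and isometrically.

Now let $r$ be irrational. A nonzero Teichm\"uller expansion then has a single term of least valuation, so $B_r$ is a valued field with value group $\Z+r\Q$. Hence $F_r=B_r\otimes_{\Qb}E$ is a valued field too, totally ramified over $B_r$. When $r$ is fixed we write $F$ and $v$ for $F_r$ and $v_r$.

\begin{defn}
The \emph{degree} of a nonzero element or vector $u$ over $F_r$ is the unique rational number $\deg u$ such that $v_r(u)\in\Q+(\deg u)\tau(r)$.
\end{defn}

Thus $\deg t=1$, and $\deg$ is a homomorphism on $F_r^\times$. If $u$ has entries in $B\otimes_{\Qb}E$, then $\deg u$ is the derivative of $r\mapsto v_r(u)$ divided by $\tau'(r)$.

\subsection{Almost eigenvectors for inertia}

\begin{prop}
\label{prop:key}
There is a constant $c_0>0$, depending only on $p$, with the following property. Let $r$ be irrational, let $u\in F_r^\times$, and let $\eta:\Z_p^\times\to\cO_E^\times$ be a continuous character. Suppose that $A\ge c_0$ and that
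\[
gu/u\equiv\eta(\chi(g))\pmod{p^A}\qquad\text{for all }g\in I.
\]
Then $\mu=\deg u$ is an integer, and $\eta(a)\equiv a^\mu\pmod{p^{A-c_0}}$ for all $a\in\Z_p^\times$. In particular, if $\eta=1$ then $v(\mu)\ge A-c_0-2$.
\end{prop}

\begin{proof}
The last assertion follows from the others by taking $a=1+p^2$. If $g\in G$ lifts Frobenius, then $g^{-1}\varphi:F_{pr}\to F_r$ is an $E$-linear isometric isomorphism that preserves degrees and the hypothesis. So we may assume $1/p<r<1$. Write $\tau=\tau(r)$. We may also replace $u$ by any $u'$ with $v(u'/u-1)\ge A-O(1)$, at the cost of lowering $A$ by $O(1)$.

Let $F^{(n)}\subset F$ be the closure of $E(T_n)$. Since $\tau$ is irrational, it consists of the convergent Laurent series $\sum a_iT_n^i$ over $E$, and the nonzero terms of such a series have distinct valuations.

\emph{Step 1: we may assume $u\in F^{(n)}$ for some $n$.} The field $\C_p^\flat$ is the completed algebraic closure of the perfect field $k_\infty=\bigcup_n\overline{\F}_p((\eps^{1/p^n}-1))$, whose absolute Galois group is $I\cap\ker\chi$. By approximation we may assume that $u$ is a finite $E$-linear combination of Teichm\"uller lifts from a finite Galois extension $k'/k_\infty$.

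Choose $\alpha\in k'$ of trace $1$. Taking $p$-power roots, we arrange that $-1/2<v(\alpha)\le0$. With $s$ running over $\mathrm{Gal}(k'/k_\infty)$, the sum $\sum_s s[\alpha]$ lies in $1+p[\alpha]W(\cO^\flat)$, so it has valuation $0$. Therefore
\[
u'=\sum_s s([\alpha]u)\Big/\sum_s s[\alpha]
\]
satisfies $v(u'/u-1)\ge A-1$. Its numerator and denominator are $E$-linear combinations of elements of $W(\cO_{k_\infty})[1/[\eps-1]]$. This ring lies in the closure of $\bigcup_nF^{(n)}$: for $x\in\cO_{k_\infty}$ we have $[x]=\lim y_j^{p^j}$, where $y_j\in\bigcup_nW(\overline{\F}_p)[[T_n]]$ lifts $x^{1/p^j}$.

\emph{Step 2: we may assume $u\in F^{(2)}$.} Take $g\in I$ with $\chi(g)=1+p^2$, and put $\lambda=\eta(1+p^2)$. Let $n\ge3$. The elements $T_n^i$, $0\le i<p$, are an orthogonal basis of $F^{(n)}$ over $F^{(n-1)}$. So each $y\in F^{(n)}$ is uniquely $\sum_{0\le i<p}X_n^iy_i$ with $y_i\in F^{(n-1)}$, and $v(y_i)\ge v(y)-p\tau/p^n$. Since $gX_n=X_nX_{n-2}$, the operator $g-\lambda$ respects this decomposition.

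For nonzero $y_i$ with $0<i<p$, formula \eqref{eq:tau} gives
\[
v(gy_i/y_i-1)\ge v(gT_{n-1}/T_{n-1}-1)=(p^3-p)\tau/p^n>p^2\tau/p^n=v(X_{n-2}^i-1).
\]
Hence $g(X_n^iy_i)/(X_n^iy_i)-1$ has valuation $p^2\tau/p^n$. This is irrational, so it differs from $v(\lambda-1)$, and
\[
v\big((g-\lambda)(X_n^iy_i)\big)\le v(y_i)+p^2\tau/p^n.
\]
It follows that both $y-y_0$ and $(g-\lambda)y_0$ have valuation at least $v((g-\lambda)y)-(p^2+p)\tau/p^n$. Starting from $y=u$, we descend one level at a time. The losses have bounded sum.

\emph{Step 3: $\mu$ is an integer.} Take $g\in I$ with $\chi(g)=a=1+p^5$. Then $v(gT_2/T_2-1)>3$, so $g-1$ raises valuations on $F^{(2)}$ by at least $3$. Consequently $v(\eta(a)-1)\ge3$. The operator $\nabla=\log g/\log a$ is the derivation $t\,d/dt$ of $F^{(2)}$, as one checks on $X_2$. Since $\log g-\log\eta(a)$ is $g-\eta(a)$ times an operator that does not lower valuations,
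\begin{equation}
\label{eq:nabla}
v(\nabla u/u-w)\ge A-O(1),\qquad\text{where } w=\log\eta(a)/\log a\in E.
\end{equation}

For nonzero $y\in F^{(n)}$, the residue of $dy/y$ in the variable $T_n$ is the exponent of the dominant term of $y$. This is the integer $p^n\deg y$. Also $dt/t$ is $dT_n/T_n$ times an element of valuation $O(1)$ when $n\le2$. Multiplying \eqref{eq:nabla} by $dt/t$ and taking residues in $T_2$, we find that $\mu\in p^{-2}\Z$ and $v(\mu-w)\ge A-O(1)$.

Next write $u=\sum_{0\le i<p^2}X_2^iu_i$ with $u_i\in F^{(0)}$. The projections onto the summands lower valuations by $O(1)$ at most, and they commute with $\nabla$. Choose $i$ with $v(u_i)\le v(u)$. Then
\[
v(\nabla u_i/u_i+it/p^2-w)\ge A-O(1).
\]
Multiply by $dt/t$ and take residues in $T_0$. As $\Res(dt)=0$ and $\Res(dt/t)=1$, we see that $w$ is congruent to an integer modulo $p^{A-O(1)}$. So $\mu\in\Z$.

\emph{Step 4: the character.} Replace $u$ by $ut^{-\mu}$ and $\eta(a)$ by $\eta(a)a^{-\mu}$, so that $\mu=0$. Write $u=\sum a_iT_2^i$; the dominant term is $a_0$. Step 3 gives $v(\nabla u/u)\ge A-O(1)$, that is,
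\[
v(ia_iT_2^i)\ge v(u)+A-O(1)\qquad\text{for all }i.
\]
If $g\in I$ and $\chi(g)\in1+p\Z_p$, then $v(gT_2/T_2-1)\ge v(T_1/T_2)\ge p^{-2}$. Thus $v((gT_2/T_2)^i-1)\ge v(i)-O(1)$, and so $v(gu/u-1)\ge A-O(1)$. This proves the congruence for $\eta$ on $1+p\Z_p$. Finally, $v(gu/u-1)>0$ for every $g\in I$, because the dominant term of $u$ is constant. So $\eta$ is trivial on the roots of unity of order prime to $p$.
\end{proof}

From now on we put $c=c_0+10$.

\subsection{The valuation of a period}
\label{sec:profiles}

Let $\rho:G_K\to\GL_n(\cO_L)$ have a period of slope $h$, with eigenvalue $\alpha$. Since $\alpha\neq0$, the period lies in $(B\otimes_{\Q_p}L)^n$. The ring $\Qb\otimes_{\Q_p}L$ is a product of fields, permuted transitively by $\varphi$. Fix one of them, $E$. After applying a power of $\varphi$ to the period, we may assume that its component $z\in(B\otimes_{\Qb}E)^n$ is nonzero. We call $z$ a period as well.

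Let $I_K$ be the inertia group of $K$, let $g_0\in G_K$ lift the $q$-power Frobenius, and put $\Sigma=g_0^{-1}\varphi_q$. This is an $E$-linear automorphism of $B\otimes_{\Qb}E$ with $v_r\circ\Sigma=v_{qr}$. With all operators acting on coordinates, we have
\begin{equation}
\label{eq:period}
z=\rho(g)\,gz\quad(g\in I_K),\qquad\Sigma z=\alpha\rho(g_0)z.
\end{equation}
Hence $\psi(r)=v_r(z)$ is a profile of slope $h$ in the following sense.

\begin{defn}
A \emph{profile of slope $h$} is a concave, piecewise linear function $\psi$ on $(0,\infty)$ with $\psi(qr)=\psi(r)+h$.
\end{defn}

\begin{lem}
\label{lem:profile}
Let $\psi_i$ be a profile of slope $h_i$ for $0\le i\le n$.
\begin{enumerate}
\item We have $0\le\psi_i'(r)/\tau'(r)\le ph_i$ wherever the derivatives exist.
\item If $h_j>qh_i$, then $\psi_j'(r^+)>\psi_i'(r^-)$ for every $r$.
\item Suppose that $h_{i+1}>qh_i$ for $1\le i<n$, and that for almost every $r$ two of $\psi_0'(r),\dots,\psi_n'(r)$ are equal. Then $h_0\in\{h_1,\dots,h_n\}$.
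\end{enumerate}
\end{lem}

\begin{proof}
Concavity on $[r/q,qr]$ gives
\[
\frac{h_i}{(q-1)r}\le\psi_i'(r^+)\le\psi_i'(r^-)\le\frac{qh_i}{(q-1)r}.
\]
This proves that $h_i\ge0$, and it proves Part 2. In the same way $\tau'(r)\ge1/((p-1)r)$, which gives Part 1.

In Part 3 we have $\psi_1'<\dots<\psi_n'$ by Part 2. So, away from a discrete set, $\psi_0'(r)=\psi'_{i(r)}(r)$ for a unique index $i(r)\ge1$. The step function $i(r)$ cannot jump upward, since $\psi_0'$ would then jump upward by Part 2. As $i(qr)=i(r)$, it is constant. Now integrate from $1$ to $q$.
\end{proof}

\section{Properness modulo $p^m$}
\label{sec:proper}

\subsection{Representations of any dimension}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose bases in which the $V_i$ are given by integral matrices that are congruent modulo $p^m$, and take periods $z_i$ as in Section~\ref{sec:profiles}. Fix an irrational $r$. By Lemma~\ref{lem:profile}, it is enough to show that two of the $z_i\in F^n$ have the same degree.

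Let $I_K$ act on $F^n$ semilinearly and isometrically, using the matrices of $V_0$. For this action $v(g\cdot z_i-z_i)\ge v(z_i)+m$ for all $i$. Write $z_i=u_iy_i$ with $u_i\in F^\times$ and $v(y_i)=0$.

Number the vectors from $1$ to $n+1$ so that each $y_j$ is at least as far from the span of its predecessors as any later vector is. Gaussian elimination then gives orthogonal vectors $o_j$, possibly zero, such that $y_j-o_j$ is an $\cO_F$-linear combination of $y_1,\dots,y_{j-1}$. Their valuations $\delta_j$ satisfy $0=\delta_1\le\dots\le\delta_{n+1}=\infty$. In particular
\begin{equation}
\label{eq:independent}
v\Big(\sum_{i\le j}\mu_iy_i\Big)\le\delta_j+\min_iv(\mu_i)\qquad(\mu_i\in F).
\end{equation}

There is some $j\le n$ with $\delta_j<m$ and $\min(\delta_{j+1},m)-\delta_j\ge m/n$. Write $y_{j+1}=\sum_{i\le j}\lambda_iy_i+o_{j+1}$ with $\lambda_i\in\cO_F$, and put $s_i=\lambda_iu_{j+1}/u_i$. Applying $g-1$ to the relation
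\[
z_{j+1}=\sum_{i\le j}s_iz_i+u_{j+1}o_{j+1}
\]
shows that $\sum_{i\le j}(gs_i-s_i)z_i$ has valuation at least $v(u_{j+1})+\min(\delta_{j+1},m)$. By \eqref{eq:independent},
\[
v(gs_i-s_i)\ge v(u_{j+1}/u_i)+m/n\qquad(g\in I_K).
\]
Some $\lambda_i$ is a unit, because $\delta_{j+1}>0$. For this $i$ we have $gs_i/s_i\equiv1\pmod{p^{m/n}}$ and $\deg s_i=\deg z_{j+1}-\deg z_i$.

The product of the translates of $s_i$ by representatives of $I/I_K$ satisfies the same congruence for all $g\in I$. By Proposition~\ref{prop:key}, $e\deg s_i$ is an integer of valuation at least $m/n-c_0-2$. By Lemma~\ref{lem:profile}, its real absolute value is at most $p^{m/n-c+1}$. So it is zero.
\end{proof}

\begin{rem}
\label{rem:exponent}
Let $j\ge0$ be a multiple of $2(p-1)p^s$, and let $M_j$ be the companion matrix of $X^n-j^n$. The representations $g\mapsto\exp(-M_j\log\chi(g))$ of $G$ are all congruent modulo $p^{ns}$. The $j$th contains $\chi^{-j}$, so it has a period of slope $j$. Thus the conclusion of Theorem~\ref{thm:local} can fail for slopes of size $O(p^{m/n})$.
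\end{rem}

\subsection{Eigenforms}

An eigenform over $\C_p$ can be replaced by a nearby $\overline{\Q}_p$-point of its eigencurve without changing its slope, or its eigenvalues and weight modulo $p^m$. So we consider eigenforms over finite extensions $L$ of $\Q_p$, which we enlarge when necessary.

Let $V_f$ be the semisimple representation of $G_\Q$ on which the geometric Frobenius at $\ell$ has trace $a_\ell(f)$ for almost all $\ell$. It is odd, and $(\det V_f)^{-1}=(w_f\circ\chi)\chi^{-1}$ on $I$. We use the theorem that
\[
D^+_{\mathrm{cris}}(V_f|_G)^{\varphi=a_p(f)}\ne0.
\]
This is \cite[Theorem 6.3]{Kis}; see \cite{Liu,DL} for arbitrary $p$ and tame level. (A period of a representation gives a period of its semisimplification, by left exactness.)

By Chebotarev's theorem, eigenforms that are congruent modulo $p^m$ have traces congruent modulo $p^m$ on all of $G_\Q$. Their determinants, and hence their weights, are then congruent modulo $p^{m-1}$. Their lattices need not be isomorphic modulo $p^m$. The next lemma, which uses the coordinates of Wiles \cite{Wil}, shows that any loss is offset by the matrices being nearly diagonal. Put $m'=m-3$.

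\begin{lem}
\label{lem:normal}
Let $f_1,f_2,f_3$ be congruent modulo $p^m$. There are a number $\beta\in[0,m'/2]$ and bases of the $V_{f_i}$ such that the resulting matrices $\rho_i(g)$ are integral, are diagonal modulo $p^\beta$, and satisfy $\rho_i\equiv\rho_j\pmod{p^{m'-\beta}}$.
\end{lem}

\begin{proof}
Choose bases in which a complex conjugation $\iota$ acts by $\diag(1,-1)$. The diagonal entries of $\rho_i(g)$ are $(\tr\rho_i(g)\pm\tr\rho_i(\iota g))/2$. They have valuation at least $-1$ and are independent of $i$ modulo $p^{m-1}$. So the products
\[
\rho_i^{12}(g)\rho_i^{21}(g')=\rho_i^{11}(gg')-\rho_i^{11}(g)\rho_i^{11}(g')
\]
have valuation at least $-2$ and are independent of $i$ modulo $p^{m-2}$. Let $\nu$ be their least valuation for $i=1$. If $\nu\ge0$, the two diagonal entries have integral sum and product, so they are integral.

If $\nu\ge m'$, rescale each basis so that all off-diagonal entries have valuation at least $m'/2$, and take $\beta=m'/2$.

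Otherwise let $(g_1,g_2)$ attain $\nu$. Rescale so that $\rho_i^{12}(g_1)$ is independent of $i$ and has valuation $\nu/2$. Dividing the products first by $\rho_i^{12}(g_1)$ and then by $\rho_i^{21}(g_2)$, we see that all off-diagonal entries have valuation at least $\nu/2$ and are independent of $i$ modulo $p^{m-2-\nu/2}$. If $\nu\ge0$, take $\beta=\nu/2$. If $\nu<0$, the lattice spanned by $\rho_1(G_\Q)\cO_L^2$ lies between $\cO_L^2$ and $p^{-1}\cO_L^2$. It is therefore stable under all the $\rho_i$, and they agree on it modulo $p^{m-3}$. Use a basis of this lattice and take $\beta=0$.
\end{proof}

Now let $S$ be as in Theorem~\ref{thm:main}, and let $f_1,f_2,f_3\in S$ have slopes $h_1,h_2,h_3$; repetitions are allowed. In the bases of Lemma~\ref{lem:normal}, take periods $z_i$ with profiles $\psi_i$. Here $q=p$. Put
\[
\Delta_{ij}=\det(z_i,z_j),\qquad\theta_{ij}(r)=v_r(\Delta_{ij})-\psi_i(r)-\psi_j(r),\qquad\theta_0=m'/2-\beta\ge0.
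\]
For irrational $r$, the number $p^{-\theta_{ij}(r)}$ is the chordal distance between the points $z_i$ and $z_j$ of $\mathbb{P}^1(F_r)$.

\begin{lem}
\label{lem:angle}
Let $r$ be irrational.
\begin{enumerate}
\item If $\theta_{ij}(r)>\theta_0$, then $\deg z_i=\deg z_j$.
\item If $\theta_{ij}(r)\le\theta_0+1$, then $\kappa=\deg\Delta_{ij}$ is a nonnegative integer, and $w_f(a)\equiv a^{\kappa+1}\pmod{p^{m/2-c_0-3}}$ for all $f\in S$ and $a\in\Z_p^\times$. The integer $\kappa$ depends only on $S$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Write $z_i=(x_i,y_i)$. As $\theta_{ij}(r)>0$, the same coordinate, say the first, has least valuation in both $z_i$ and $z_j$. Then $v(y_i/x_i-y_j/x_j)=\theta_{ij}(r)$. By \eqref{eq:period},
\[
x_i/gx_i=\rho_i^{11}(g)+\rho_i^{12}(g)\,g(y_i/x_i)\qquad(g\in I).
\]
The right sides for $i$ and $j$ differ by an element of valuation at least $\min(m'-\beta,\beta+\theta_0)=m'/2$. Applying Proposition~\ref{prop:key} to $x_i/x_j$, we find that $\deg z_i-\deg z_j$ is an integer of valuation at least $m'/2-c_0-2$. Its real absolute value is at most $p^{m/2-c+1}$, so it is zero.

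2. For $g\in G$ and vectors $y,y'$ over $F_r$ we have
\begin{equation}
\label{eq:det}
v\big(\det(\rho_i(g)y,\rho_j(g)y')-\det\rho_i(g)\det(y,y')\big)\ge v(y)+v(y')+m'-\beta.
\end{equation}
With the first equation of \eqref{eq:period}, this gives
\[
g\Delta_{ij}/\Delta_{ij}\equiv\det\rho_i(g)^{-1}\pmod{p^{m'/2-1}}\qquad(g\in I).
\]
Proposition~\ref{prop:key} now shows that $\kappa\in\Z$ and gives the congruence for the weights.

With the second equation of \eqref{eq:period}, the estimate \eqref{eq:det} shows that
\begin{equation}
\label{eq:periodic}
\min(\theta_{ij},m'-\beta)\ \text{ is invariant under }r\mapsto pr.
\end{equation}
Since $\theta_{ij}(r)\le\theta_0+1<m'-\beta$, the concave function $s\mapsto v_s(\Delta_{ij})$ increases by exactly $h_i+h_j$ on each of $[r/p,r]$ and $[r,pr]$. As in Lemma~\ref{lem:profile}, it follows that
\[
0\le\kappa\le p(h_i+h_j)\le2p^{m/2-c+1}.
\]
The congruence for the weights determines $\kappa$ modulo $p^{m/2-c_0-5}$, so it has only one solution in this range.
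\end{proof}

Call two nonnegative numbers \emph{comparable} if neither exceeds $p$ times the other.

\begin{prop}
\label{prop:pair}
Suppose that $h_1<h_2$. Then the hypothesis of Part 2 of Lemma~\ref{lem:angle} holds for some $r$, so that $\kappa$ is defined. Either $h_1+h_2=\kappa$, or $h_1$, $h_2$ and $\kappa/2$ are pairwise comparable.
\end{prop}

\begin{proof}
Write $\theta=\theta_{12}$. As $h_1\ne h_2$, there is an irrational $r$ with $\psi_1'(r)\ne\psi_2'(r)$, and there $\theta(r)\le\theta_0$. If $\theta\le\theta_0+1$ everywhere, then $v_r(\Delta_{12})$ has derivative $\kappa\tau'(r)$ at every irrational $r$. Integrating from $1$ to $p$ and using \eqref{eq:periodic} gives $h_1+h_2=\kappa$.

Otherwise \eqref{eq:periodic} shows that the continuous, piecewise linear function $\theta$ crosses the band $(\theta_0,\theta_0+1)$ both upward and downward. At irrational points where $\theta$ lies in this band, both parts of Lemma~\ref{lem:angle} apply, so
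\[
\psi_1'=\psi_2',\qquad\theta'=\kappa\tau'-2\psi_1'.
\]
Thus $\psi_1'=\psi_2'<\kappa\tau'/2$ at one point, and $\psi_1'=\psi_2'>\kappa\tau'/2$ at another. Since $\kappa\tau/2$ is a profile of slope $\kappa/2$, Part 2 of Lemma~\ref{lem:profile} gives the comparability.
\end{proof}

\begin{prop}
\label{prop:triple}
If $h_2>ph_1$, then $h_3\in\{h_1,h_2\}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:profile}, it suffices to show that two of the $z_i$ have equal degree at each irrational $r$. This is clear if $\theta_{ij}(r)>\theta_0$ for some $i\ne j$. If not, all three determinants have degree $\kappa$. The chordal distance is an ultrametric, so two of the three numbers $\theta_{ij}(r)$ are equal, say $\theta_{ij}(r)=\theta_{il}(r)$ with $\{i,j,l\}=\{1,2,3\}$. Then $v(z_j)-v(z_l)=v(\Delta_{ij})-v(\Delta_{il})$ is rational, so $\deg z_j=\deg z_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
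By Proposition~\ref{prop:pair}, $\kappa$ is defined and positive. Put $k=\kappa+1$; the congruence for the weights is in Lemma~\ref{lem:angle}. If two slopes in $S$ are not comparable, their sum is $\kappa$ by Proposition~\ref{prop:pair}, and there is no third slope by Proposition~\ref{prop:triple}. This is case (i).

Suppose instead that all slopes are comparable. Given a slope $h$, choose a different slope $h'$. By Proposition~\ref{prop:pair}, $\kappa/2$ is comparable to $h$ or lies between $h$ and $h'$, so it is comparable to $h$ in either event. Case (ii) holds with $H$ the infimum of $\kappa/2$ and the slopes.
\end{proof}

\subsection{Punctured discs and classical forms}

\begin{cor}[Diao--Liu]
\label{cor:proper}
Let $D$ be the closed unit disc. Every morphism $D\setminus\{0\}\to\cE$ whose weight extends to $D$ extends to a morphism $D\to\cE$.
\end{cor}

\begin{proof}
The eigenvalues $a_\ell$, including $a_p$, are functions bounded by $1$. So they extend to power series on $D$ with integral coefficients, and the eigenforms at the points $d$ with $v(d)\ge m$ are congruent modulo $p^m$.

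If $a_p$ vanished at $0$ to order $n>0$, the slope at small $d$ would be $nv(d)$ plus a constant. For large $m$, the points $p^m$, $p^{m+1}$, $p^{2pm}$ would then give three distinct slopes of size $O(m)$, the last more than $p$ times the first. This contradicts Theorem~\ref{thm:main}.

Hence $a_p$ is a unit on $D$, and the map to the spectral curve of $U_p$ extends. The extension lifts to $\cE$, because $\cE$ is finite over the spectral curve and $D$ is normal.
\end{proof}

\begin{cor}
\label{cor:classical}
Let $f$ and $f'$ be newforms of weight $k\ge2$ and levels prime to $p$, congruent modulo $p^m$ with $m\ge2\log_pk+2c$. If $v(a_p(f))<(k-1)/(p+1)$, then $v(a_p(f'))=v(a_p(f))$.
\end{cor}

\begin{proof}
Let $h=v(a_p(f))$. The $p$-stabilizations of $f$ have slopes $h$ and $k-1-h>ph$. By Theorem~\ref{thm:main}, each $p$-stabilization of $f'$ has one of these two slopes. The smaller slope of $f'$ is at most $(k-1)/2$, so it equals $h$. As $h<(k-1)/2$, it also equals $v(a_p(f'))$.
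\end{proof}

\section{Sharpness}
\label{sec:sharp}

In this section $n$ is a large integer, and implied constants are independent of $n$. Call a pair $\gamma=(\gamma_1,\gamma_2)$ of positive multiples of $p^n$ \emph{allowed} if $p\gamma_1<\gamma_2\le p^{3n^2}$. For $\gamma$ allowed or $\gamma=0$, put
\[
\sigma_1=\gamma_1+\gamma_2,\qquad\sigma_2=\gamma_1\gamma_2,\qquad d_i=(p-1)\gamma_i,\qquad\kappa=d_1+d_2+1.
\]
For two such pairs, put
\[
m(\gamma,\gamma')=\min\big(3n,\ v(\sigma_1-\sigma_1'),\ v(\sigma_2-\sigma_2')\big)\ge n.
\]
We will attach an eigenform of slope about $d_1$ to each $\gamma$, with congruences of depth about $m(\gamma,\gamma')$. Both parts of Theorem~\ref{thm:sharp} come from the fact that this depth depends only on symmetric functions of $\gamma_1$ and $\gamma_2$.

\subsection{A hypergeometric equation}

Let $\gamma$ be allowed, and let $\vartheta=x\,d/dx$. Comparing coefficients shows that the equation
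\[
(\vartheta-\gamma_1)(\vartheta-\gamma_2)y=x(\vartheta-p\gamma_1)(\vartheta-p\gamma_2)y
\]
has the polynomial solutions
\begin{align*}
y_1&=x^{\gamma_1}\sum_{l=0}^{d_1}\binom{d_1}{l}\binom{p\gamma_2-\gamma_1}{l}\binom{\gamma_2-\gamma_1-1}{l}^{-1}(-x)^l,\\
y_2&=x^{\gamma_2}\sum_{l=0}^{d_2}\binom{d_2}{l}\binom{\gamma_2-p\gamma_1+l-1}{l}\binom{\gamma_2-\gamma_1+l}{l}^{-1}(-x)^l.
\end{align*}
By Kummer's theorem, all these binomial coefficients have valuation $O(n^2)$. Let $b_i$ be the leading coefficient of $y_i$, that of $x^{p\gamma_i}$. We have $\vartheta Y=AY$, where
\[
Y=\begin{pmatrix}y_1&y_2\\ \vartheta y_1&\vartheta y_2\end{pmatrix},\qquad
A(x)=\begin{pmatrix}0&1\\ -\sigma_2\frac{1-p^2x}{1-x}&\sigma_1\frac{1-px}{1-x}\end{pmatrix}.
\]
Abel's formula gives $\det Y=(\gamma_2-\gamma_1)x^{\sigma_1}(1-x)^{\kappa-1}$. Comparing leading coefficients, we get $b_1b_2=\pm1/p$.

The exponents of the equation at $x=1$ are $0$ and $\kappa$. So there is a nonzero column vector $\mathbf{e}\in\Q^2$ such that $(1-x)^\kappa$ divides $(y_1,y_2)\mathbf{e}$. Both coordinates of $\mathbf{e}$ are nonzero, since $d_i<\kappa$.

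Put $A_+=A(0)$, $A_-=A(\infty)$, $\Gamma=\diag(\gamma_1,\gamma_2)$, $\delta=\diag(1,p)$, and
\[
W=\begin{pmatrix}1&1\\ \gamma_1&\gamma_2\end{pmatrix},\qquad N=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
Then $A_+W=W\Gamma$ and $A_-\delta W=p\,\delta W\Gamma$. Define $U_\pm$ by
\[
Y=U_+Wx^\Gamma=U_-\,\delta W\diag(b_1,b_2)\,x^{p\Gamma}.
\]
Thus $U_\pm$ is a matrix of polynomials in $x^{\pm1}$ with constant term $1$, and
\begin{equation}
\label{eq:U}
\vartheta U_\pm=AU_\pm-U_\pm A_\pm.
\end{equation}
For $\gamma=0$ we put $A=A_\pm=N$ and $U_\pm=1$, so that \eqref{eq:U} still holds.

\begin{lem}
\label{lem:U}
For the Gauss valuation with $v(x^{\pm1})=(p-1)/(p+1)$, the matrices $U_\pm$ attached to $\gamma$ and $\gamma'$ are congruent modulo $p^{m(\gamma,\gamma')-O(1)}$.
\end{lem}

\begin{proof}
Let $U_l$ be the coefficient of $x^{\pm l}$ in $U_\pm$, and write $m=m(\gamma,\gamma')$. The explicit formulas give $v(U_l)\ge-O(n^2)$, so the terms with $l>n^3$ can be ignored.

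Let $1\le l\le n^3$. The coefficients of $A-N$, expanded in $x^{\pm1}$, are integral linear forms in $\sigma_1,\sigma_2$. So \eqref{eq:U} expresses $(\pm l-\ad N)U_l$ as an integral bilinear function of $(\sigma_1,\sigma_2)$ and $(U_0,\dots,U_l)$. Since $(\ad N)^3=0$, the inverse of $\pm l-\ad N$ lowers valuations by at most $3v(l)<n$. As $p^n$ divides $\sigma_1$ and $\sigma_2$, induction on $l$ shows that $U_l$ is integral. Subtracting the equations for $\gamma$ and $\gamma'$, a second induction gives $v(U_l-U_l')\ge m-3v(l)$. Finally, $l(p-1)/(p+1)-3v(l)$ is bounded below.
\end{proof}

\subsection{Crystalline representations near a Tate curve}

Let $s=2/(p+1)$ and $J=[s,ps]$, and write $B_-=B_s$ and $B_+=B_{ps}$. The valuation on $B_J$ is $\min(v_s,v_{ps})$, and $\varphi$ maps $B_+$ isometrically onto $B_-$. There is an exact sequence
\begin{equation}
\label{eq:FF}
0\longrightarrow\Q_p\longrightarrow B_J\xrightarrow{\ 1-\varphi\ }B_-\longrightarrow0,
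\end{equation}
which expresses that $H^0(\cO)=\Q_p$ and $H^1(\cO)=0$ on the Fargues--Fontaine curve \cite{FF,KL}. As a sequence of $\Q_p$-Banach spaces it splits; let $R$ be a continuous linear section of $1-\varphi$.

From now on $x=[p^\flat]/p$. Then $x^{\pm1}$ has valuation $(p-1)/(p+1)$ in $B_\pm$. Each of $1-x$ and $t$ generates the kernel of Fontaine's map $B_J\to\C_p$. Let $\xi_a:G\to\Z_p$ denote the Kummer cocycle of $a\in\Q_p^\times$, formed with a chosen system $a^\flat$ of $p$-power roots. By \eqref{eq:tau}, the elements $t^j/j!$ are integral and tend to zero in $B_J$, and we have
\[
\varphi(x)=p^{p-1}x^p,\qquad g(x)=\exp(\xi_p(g)t)\,x.
\]
Put $a=1+p$ and $\xi=\xi_a/((p-1)\log a)$. The classes of $\xi_p$ and $\xi$ are a basis of $H^1(G,\Q_p(1))$.

\begin{prop}
\label{prop:family}
Fix a closed disc $\cD$ over $\Q_p$, with coordinate $u$. For large $n$ there are continuous representations $\rho_\gamma:G\to\GL_2(\cO(\cD))$, for $\gamma$ allowed or zero, with the following properties.
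\begin{enumerate}
\item $\rho_\gamma\equiv\rho_{\gamma'}\pmod{p^{m(\gamma,\gamma')-O(1)}}$.
\item $\rho_0=\begin{pmatrix}1&-\chi^{-1}(\xi_p+u\xi)\\0&\chi^{-1}\end{pmatrix}$.
\item If $\gamma$ is allowed, every specialization of $\rho_\gamma$ is crystalline, with filtration jumps $0,\kappa$ and Frobenius slopes $d_i-v(b_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
For allowed $\gamma$ and a point $u$ of $\cD$, consider the two-dimensional filtered $\varphi$-module with jumps $0,\kappa$, with $\Fil^\kappa$ spanned by $\mathbf{e}$, and with Frobenius matrix
\[
P=\diag\big(p^{d_1}(1+u\gamma_1)/b_1,\ p^{d_2}(1+u\gamma_2)/b_2\big).
\]
Its slopes $d_i-v(b_i)$ are positive and distinct and have sum $\kappa$, and $\mathbf{e}$ is not an eigenvector. So it is weakly admissible. By \cite{CF} it comes from a two-dimensional crystalline representation $V$. Suppressing the coefficient field, $V$ embeds in the $G$-stable module $M=B_J^2+t^{-\kappa}B_J\mathbf{e}$, and its elements satisfy $z=P\varphi(z)$ over $B_-$.

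Let $\Xi=\diag(1,t)$. The vector $\Xi Y\mathbf{e}$ is divisible by $t^\kappa$, and $\det(\Xi Y)$ is $t^\kappa$ times a unit. Hence $\Xi Y$ maps $M$ isomorphically onto $B_J^2$. In these coordinates Frobenius has matrix $\Phi_\gamma=\Xi YP\varphi(\Xi Y)^{-1}$, and $g\in G$ has matrix $C_\gamma(g)=\Xi Y\,g(\Xi Y)^{-1}\in\GL_2(B_J)$. Substituting the two expressions for $Y$, we obtain
\begin{align*}
\Phi_\gamma&=\Xi\,U_-\,\delta\,(1+uA_+)\,\varphi(\Xi U_+)^{-1}&&\text{over }B_-,\\
C_\gamma(g)&=\Xi\,U_\pm\exp(-\xi_p(g)tA_\pm)\,g(\Xi U_\pm)^{-1}&&\text{over }B_\pm.
\end{align*}
These formulas also make sense for $\gamma=0$, where they give
\[
\Phi_0=1+\frac{u}{pt}N,\qquad C_0=\begin{pmatrix}1&-\chi^{-1}\xi_p\\0&\chi^{-1}\end{pmatrix}.
\]
In all cases $C_\gamma(g)\,g(\Phi_\gamma)=\Phi_\gamma\,\varphi(C_\gamma(g))$. By Lemma~\ref{lem:U}, the pairs $(\Phi_\gamma,C_\gamma)$ and $(\Phi_{\gamma'},C_{\gamma'})$ are congruent modulo $p^{m(\gamma,\gamma')-O(1)}$, uniformly in $u$ and $g$.

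The element
\[
\omega=\frac{\log a-\log[a^\flat]}{(p-1)\,t\log a}\in B_J
\]
satisfies $\omega-\varphi(\omega)=1/(pt)$ and $\chi(g)\,g\omega-\omega=-\xi(g)$. So $Z_0=1+u\omega N$ satisfies $Z_0=\Phi_0\varphi(Z_0)$.

We perturb this solution, as in the proof in \cite{KL} that the \'etale locus is open. The matrix $\Phi_\gamma^*=Z_0^{-1}\Phi_\gamma\varphi(Z_0)$ is congruent to $1$ modulo $p^{n-O(1)}$. Hence
\[
Z\longmapsto1+R\big((\Phi^*_\gamma-1)\varphi(Z)\big)
\]
is a contraction on matrices over $B_J\widehat\otimes\,\cO(\cD)$. Its fixed point $Z_\gamma^*$ is close to $1$ and satisfies $Z_\gamma^*=\Phi_\gamma^*\varphi(Z_\gamma^*)$. The fixed points for $\gamma$ and $\gamma'$ are congruent modulo $p^{m(\gamma,\gamma')-O(1)}$. Put
\[
Z_\gamma=Z_0Z_\gamma^*,\qquad\rho_\gamma(g)=Z_\gamma^{-1}C_\gamma(g)\,g(Z_\gamma).
\]
The matrix $\rho_\gamma(g)$ is fixed by $\varphi$, so it has entries in $\cO(\cD)$ by \eqref{eq:FF}. Part 1 is now clear, and Part 2 is a direct computation.

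By \eqref{eq:FF} again, at each point of $\cD$ the columns of $Z_\gamma$ are a basis of the solutions of $z=\Phi_\gamma\varphi(z)$, and $G$ acts on this basis by $\rho_\gamma$. The two-dimensional space $V$ embeds in the space of solutions, so the two are equal. This proves Part 3.
\end{proof}

\subsection{Passing to modular forms}

Let $E_0/\Q$ be the elliptic curve $y^2+xy=x^3+p$, which has split multiplicative reduction at $p$. Let $f_0$ be its newform, which has slope $0$, and put $V=V_{f_0}$. Tate's uniformization gives $V|_G\cong\rho_0(u_0)$ for some $u_0\in\Q_p$. Fix a disc $\cD$ containing $u_0$.

Let $\cX$ be the rigid generic fibre of the big $p$-adic Hecke algebra of the tame level of $f_0$, generated by the Hecke operators at the good primes. It carries a two-dimensional pseudo-representation of $G_\Q$, and $f_0$ gives a point $x_0\in\cX$. We use three known results.
\begin{enumerate}
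\item[(a)] The space $\cX$ has dimension at least $3$ at every point. This is the infinite fern bound of Gouv\^ea and Mazur; see \cite[Corollary 2.28]{Eme}.
\item[(b)] If the representation at a point of $\cX$ is absolutely irreducible, and de Rham at $p$ with jumps $0$ and $\kappa>0$, then it comes from a newform of weight $\kappa+1$. Indeed, it occurs in completed cohomology by \cite[\S6.3]{Pan1} and \cite[\S7]{PT}, so \cite[Theorem 1.1.2]{Pan2} applies.
\item[(c)] The Bloch--Kato Selmer group $H^1_f(\Q,\ad V)$ vanishes \cite{NT}.
\end{enumerate}

\begin{prop}
\label{prop:global}
For large $n$ and each allowed $\gamma$ there is a classical eigenform $f_\gamma$, of bounded tame level, with slope $d_1-v(b_1)=d_1+O(n^2)$. For $\gamma,\gamma'$ allowed or zero, $f_\gamma$ and $f_{\gamma'}$ are congruent modulo $p^{m(\gamma,\gamma')-O(1)}$.
\end{prop}

\begin{proof}
Since $V$ is absolutely irreducible, near $x_0$ the pseudo-representation comes from a family $\varrho_x$ of absolutely irreducible representations. We choose its basis so that $\varrho_{x_0}|_G=\rho_0(u_0)$.

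The extension $V|_G$ is nonsplit. So $H^0(G,\ad V)=\Q_p$ and, by local duality, $H^2(G,\ad V)=0$. The Euler characteristic formula gives $\dim Z^1(G,\ad V)=8$. Choose eight functions of a representation $\rho$, each a matrix entry of some $\rho(g)$, whose differentials are a basis of the dual of $Z^1(G,\ad V)$. Write $\mathbf{c}(\rho)$ for the vector they form. These are local coordinates on the generic fibre of the framed deformation space. In particular $\mathbf{c}$ is injective on representations that are uniformly close enough to $\rho_0(u_0)$.

Let $\cZ$ be a small neighbourhood of $\zeta_0=(x_0,u_0,1,1)$ in $\cX\times\cD\times\mathbb{G}_m\times\SL_2$. By (a), it has dimension at least $8$ at $\zeta_0$. Define $\Psi_\gamma:\cZ\to\mathbb{A}^8$ by
\[
\Psi_\gamma(x,u,\lambda,Q)=\mathbf{c}\big(Q\,\varrho_x|_G\,Q^{-1}\big)-\mathbf{c}\big(\rho_\gamma(u)\otimes\unr(\lambda)\big),
\]
where $\unr(\lambda)$ is the unramified character sending Frobenius to $\lambda$.

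We claim that $d\Psi_0$ is injective at $\zeta_0$. Let $(\dot x,\dot u,\dot\lambda,\dot Q)$ be in its kernel. Then $\dot x$ defines a first order deformation of $V$ whose restriction to $G$ is an unramified twist of an extension of $\chi^{-1}$ by $1$. This is semistable, so its class at $p$ lies in $H^1_g$. The Weil--Deligne representations of $V$ are pure, so for $\ad V$ we have $H^1_g=H^1_f$ at $p$ and $H^1=H^1_f$ at the other primes. By (c) the deformation is trivial. As the Hecke algebra is generated by traces and determinants, $\dot x=0$. Taking determinants gives $\dot\lambda=0$. The line spanned by the class $\xi_p+u\xi$ is then constant to first order, so $\dot u=0$. Finally $\dot Q$ commutes with $G$ and has trace zero, so $\dot Q=0$.

By the dimension bound, $\cZ$ is therefore smooth of dimension $8$ at $\zeta_0$, and $\Psi_0$ is an isomorphism from a neighbourhood of $\zeta_0$ onto a ball around $0$. By Proposition~\ref{prop:family} and the contraction principle, each $\Psi_\gamma$ has a zero $\zeta_\gamma=(x_\gamma,u_\gamma,\lambda_\gamma,Q_\gamma)$ in this neighbourhood, and in the coordinates of the ball
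\[
\zeta_\gamma\equiv\zeta_{\gamma'}\pmod{p^{m(\gamma,\gamma')-O(1)}}.
\]
Traces are analytic functions bounded by $1$, so those of $\varrho_{x_\gamma}$ and $\varrho_{x_{\gamma'}}$ satisfy a congruence of the same form.

For large $n$ we have $\varrho_{x_\gamma}|_G\cong\rho_\gamma(u_\gamma)\otimes\unr(\lambda_\gamma)$, which is crystalline when $\gamma$ is allowed. By (b), $\varrho_{x_\gamma}$ comes from a newform. By local-global compatibility at $p$ \cite{Sai}, its level is prime to $p$, and it has a $p$-stabilization $f_\gamma$ of slope $d_1-v(b_1)$. The level is bounded, because the ramified primes lie in a fixed finite set and the Swan conductors away from $p$ depend only on the residual representation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
1. Take $\gamma=0$ and $\gamma=(jp^n,\,p^{2n}-jp^n)$ for $j=1,2$. In each case $p^{2n}$ divides $\sigma_1$ and $\sigma_2$. So the three forms are congruent modulo $p^m$ with $m=2n-O(1)$. Their slopes are $0$ and $j(p-1)p^n+O(n^2)$.

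2. Take the three pairs
\[
(p^n,\ p^{n+1}+p^{n^2}),\qquad(p^n,\ p^{n+1}+p^{2n^2}),\qquad(p^{n+1},\ p^n+p^{n^2}).
\]
Their symmetric functions agree modulo $p^{n^2}$. So the three forms are congruent modulo $p^m$ with $m=3n-O(1)$. For $\gamma=(p^n,p^{n+1}+p^j)$ with $j=n^2$ or $2n^2$, we have $d_1=(p-1)p^n$ and
\[
b_1=\pm\binom{(p^2-1)p^n+p^{j+1}}{d_1}\binom{d_1+p^j-1}{d_1}^{-1}.
\]
By Kummer's theorem these two binomial coefficients have valuations $0$ and $j-n$. The three slopes are therefore
\[
(p-1)p^n+n^2-n,\qquad(p-1)p^n+2n^2-n,\qquad(p-1)p^{n+1}+O(n^2).
\]
They are distinct and of size $O(p^{m/3})$, and the ratio of the last to the first tends to $p$.
\end{proof}

\end{document}
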